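\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{prop}{Proposition}
\newtheorem{lma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\om}{\omega}
\newcommand{\hmu}{\widehat{\mu}}
\newcommand{\til}[1]{\widetilde{#1}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Wrong-way inequalities and distortion]{Wrong-way spectral inequalities and distortion of Hamiltonian diffeomorphisms}
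\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that finitely generated groups of Hamiltonian diffeomorphisms have no distorted elements, for a class of closed symplectic manifolds that contains all Calabi--Yau and all negatively monotone manifolds. This settles the distortion problem for the tori $T^{2n}$, $n\geq 2$, where Polterovich's theorem of 2002 bounds the word length of the $k$-th iterate from below only by $\sqrt{k}$. The main step reverses the triangle inequality for the spectral norm under an index condition. We give applications to nilpotent groups, to the Zimmer program, and to the growth of derivatives.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a finitely generated group with word length $\|\cdot\|$. An element $g\neq 1$ is \emph{undistorted} if $\|g^k\|\geq \tau k$ for some $\tau>0$ and all $k\geq 1$, and \emph{distorted} otherwise. The distortion problem asks whether a finitely generated subgroup of the Hamiltonian group $\Ham(M,\om)$ of a closed symplectic manifold can contain a distorted element. It originates in the work of Polterovich \cite{P} on the Zimmer program. He proved that the answer is negative if $\pi_2(M)=0$ and $\om$ has a bounded primitive on the universal cover. On the torus $T^{2n}$ his method gives only $\|\phi^k\|\geq \tau\sqrt{k}$. This is exactly the rate of the center of the Heisenberg group, so it does not exclude even the simplest example of distortion. In this paper we prove the optimal, linear, bound for all tori, and for a much larger class of manifolds.

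Our main inequality resembles those in Shelukhin's proof \cite{S} of Viterbo's conjecture for the torus. Products in Floer theory give inequalities between spectral invariants in one direction only. Shelukhin obtains inequalities in the opposite direction, which he calls ``wrong way Lusternik--Schnirelmann inequalities'', under a vanishing hypothesis. We prove a wrong-way inequality that compares a Hamiltonian diffeomorphism with its square, and we show that distortion forces the vanishing it requires.

Throughout, $(M,\om)$ is closed and connected of dimension $2n$, with universal cover $\til M$ and first Chern class $c_1$.

\begin{df}\label{def}
We call $(M,\om)$ \emph{coarsely non-positive} if there is a constant $a\geq 0$ such that a closed two-form in the class $c_1+a[\om]\in H^2(M;\R)$ pulls back to $d\alpha$ on $\til M$, where the one-form $\alpha$ is bounded with respect to a metric lifted from $M$.
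\end{df}

The condition depends neither on the two-form nor on the metric. It holds with $\alpha=0$ if $c_1=-a[\om]$ for some $a\geq 0$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $(M,\om)$ be coarsely non-positive, and let $G\subset\Ham(M,\om)$ be a finitely generated subgroup. Then every $\phi\in G\setminus\{\id\}$ is undistorted in $G$.
\end{thm}

This conclusion was known for symplectically hyperbolic manifolds \cite{P}, with another proof by Gal and K\k{e}dra \cite{GK}. For $T^2$ it was known by two-dimensional methods, due to Franks and Handel \cite{FH}; see also Wang \cite{W}. For general manifolds with $\pi_2(M)=0$, \cite[Theorem 1.6.A]{P} gives a lower bound in terms of the growth of primitives of $\om$ on $\til M$. Atallah and Shelukhin \cite{AS} excluded elements of finite order, the most distorted ones, on Calabi--Yau and negatively monotone manifolds. To our knowledge, Theorem \ref{thm:main} is new already for $T^4$ and for K3 surfaces.

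The essential case is $a=0$. To state the inequality on which it rests, write $\gamma$ for the spectral norm and $\hmu$ for the mean index of a contractible fixed point. Both are recalled in Section \ref{sec:prelim}. The triangle inequality gives $\gamma(\phi^2)\leq 2\gamma(\phi)$.

\begin{thm}\label{thm:reverse}
Assume that $c_1$ vanishes on $\pi_2(M)$, and let $\phi\in\Ham(M,\om)$. If every contractible fixed point of $\phi^2$ satisfies $|\hmu|<1$, then
\[\gamma(\phi^2)\geq 2\gamma(\phi).\]
If all contractible periodic points of $\phi$ have mean index zero, then $\gamma(\phi^k)=k\,\gamma(\phi)$ for all $k\geq 1$.
\end{thm}

Let us describe the strategy. Polterovich measures iterates by the action difference of two fixed points. A word of length $w$ moves a point along a loop of length $O(w)$, and on the torus such a loop can enclose area of order $w^2$. This is the source of the square root. We use two other measurements, the mean index and the spectral norm, both of which are $O(w)$ when $a=0$. Neither suffices alone. The spectral norm is bounded on the iterates of a map supported in a small ball, while all mean indices vanish for a shear $(q,p)\mapsto(q+\nabla h(p),p)$. Theorem \ref{thm:reverse} says that the two measurements cannot fail together.

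\begin{rmk} We comment on a parallel with \cite{S} and on the origins of the argument.
\begin{enumerate}[label=\roman*.]
\item In \cite{S}, operations of Seidel and Solomon \cite{SS} raise degree from the point class to the fundamental class at a bounded cost in action. They exist because a primary product vanishes. By Poincar\'e duality, our inequality is the one that would follow from a filtered operation taking $[pt]\otimes[pt]$ to $[pt]$. Compared with the product, this again raises degree by the full dimension. Our vanishing hypothesis is that the Floer complex is zero above the degree of $[M]$. Under it the dual statement can be checked directly. The main theorem of \cite{S} itself is used for Theorem \ref{thm:torus}.
\item The special behavior of orbits of extreme degree under iteration is familiar from the proofs of the Conley conjecture by Hingston \cite{Hi} and Ginzburg \cite{Gi}. For an isolated orbit, \c{C}ineli \cite{Ci} expressed it through the local product. The linear analysis of the constant pair of pants is due to Seidel \cite{Se2}. Theorem \ref{thm:reverse} is global, and makes no assumption on the structure of the fixed point set.
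\item The estimate of the mean index by word length uses the Maslov quasimorphism as in Barge and Ghys \cite{BG}. The case $a>0$, which is easier, combines it with the augmented action used by Ginzburg and G\"urel \cite{GG}.
\end{enumerate}
\end{rmk}

\subsection{Coarse non-positivity: examples and non-examples}

Definition \ref{def} holds with $a=0$ if $c_1$ is torsion. This covers tori with any linear symplectic form, K3 surfaces, and all closed Calabi--Yau and hyperk\"ahler manifolds. It also covers nilmanifolds and solvmanifolds with invariant symplectic forms, whose tangent bundles are symplectically trivial. By Gromov \cite{Gr}, it holds with $a=0$ for compact quotients of bounded symmetric domains, such as surfaces of genus at least two. For fixed $a$ the class is closed under products, since the primitives add. Thus $T^2\times\Sigma_g$ is an example for every $g\geq1$.

With $a>0$ we obtain the negatively monotone manifolds, such as smooth hypersurfaces of degree greater than $n+2$ in $\C P^{n+1}$. In particular, Theorem \ref{thm:main} applies to every closed K\"ahler--Einstein manifold of non-positive scalar curvature.

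The sign of $a$ matters: $\C P^n$ satisfies the condition with $a<0$, and has Hamiltonian diffeomorphisms of finite order.

\subsection{Applications}

\subsubsection{Nilpotent groups and lattices}

Every right-angled Artin group embeds in every Hamiltonian group, by Kapovich \cite{Ka}. In contrast, Theorem \ref{thm:main} gives the following restrictions.

\begin{cor}\label{cor:groups}
Let $(M,\om)$ be coarsely non-positive.
\begin{enumerate}[label=\roman*.]
\item Every nilpotent subgroup of $\Ham(M,\om)$ is abelian. In particular, the Heisenberg group does not embed in $\Ham(T^{2n})$.
\item No non-uniform lattice in $SU(m,1)$ or $Sp(m,1)$, $m\geq 2$, or in $F_4^{-20}$, embeds in $\Ham(M,\om)$.
\item Let $\Gamma$ be an irreducible non-uniform lattice in a connected semisimple Lie group of real rank at least two, with finite center and no compact factors. Then every homomorphism $\Gamma\to\Ham(M,\om)$ is trivial.
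\end{enumerate}
\end{cor}

There is no restriction on the dimension of $M$. The last statement was proved in \cite[1.6.J]{P} for manifolds with $\pi_2(M)=0$ on whose universal cover $\om$ has primitives of polynomial growth.

\subsubsection{Groups without rotation}

\begin{cor}\label{cor:abelian}
Assume that $c_1$ vanishes on $\pi_2(M)$. Then every non-abelian subgroup of $\Ham(M,\om)$ contains an element with a contractible fixed point of non-zero mean index.
\end{cor}

\subsubsection{Growth of derivatives on tori}

An open problem in \cite[Section 1.4]{P} asks whether the differentials of the iterates of a non-trivial Hamiltonian diffeomorphism can fail to grow linearly when $\pi_2(M)=0$. On $T^{2n}$, $n\geq2$, the bound proved there is again $\sqrt k$. Combining Theorem \ref{thm:reverse} with \cite{S}, we obtain the linear bound for second derivatives.

\begin{thm}\label{thm:torus}
Equip $T^{2n}$ with a linear symplectic form, and let $\phi\in\Ham(T^{2n})\setminus\{\id\}$. Then there is $\tau>0$ such that $\max|d^2\phi^k|\geq \tau k$ for all $k\geq 1$. Moreover, $\phi$ is undistorted in every finitely generated subgroup of $\Symp_0(T^{2n})$ that contains it.
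\end{thm}

Shears show that the linear rate is optimal.

\subsubsection{Outlook}

We do not solve the growth problem for first derivatives. Our argument also leaves open the distortion problem for aspherical manifolds that are neither symplectically hyperbolic nor coarsely non-positive. For cocompact lattices, Corollary \ref{cor:abelian} shows that it would suffice to prove the vanishing of mean indices.

\section{Preliminaries}\label{sec:prelim}

A Hamiltonian is a smooth function $H:\R/\Z\times M\to\R$. Its vector field is defined by $\iota_{X_H^t}\om=-dH_t$, and its flow is $\phi^t_H$. We write $H^{(k)}(t,x)=kH(kt,x)$ and $\overline H(t,x)=-H(-t,x)$. Their time-one maps are the $k$-th iterate and the inverse of $\phi^1_H$. We write $F\#H$ for the usual Hamiltonian generating $\phi^t_F\phi^t_H$.

By an \emph{orbit} of $H$ we mean a contractible one-periodic orbit, and we call its initial point a contractible fixed point. A capped orbit $\bar x=(x,u)$ is an orbit with a disk $u$ bounding it. Two cappings are identified if $\om$ and $c_1$ vanish on their difference. The action is
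\[\cA_H(\bar x)=\int_0^1H(t,x(t))\,dt-\int_u\om.\]
The $k$-th iterate $\bar x^k$ is a capped orbit of $H^{(k)}$, of action $k\cA_H(\bar x)$.

We normalize the Conley--Zehnder index $\mu$ so that a maximum of a $C^2$-small Morse function has index $n$. The mean index $\hmu$ is defined for all capped orbits, degenerate or not \cite{SZ}. It is continuous under smooth convergence of Hamiltonians and capped orbits, and it changes sign when an orbit of $H$ is reversed to an orbit of $\overline H$. It satisfies
\begin{equation}\label{eq:mean}
\hmu(\bar x^k)=k\,\hmu(\bar x),\qquad |\mu(\bar x)-\hmu(\bar x)|\leq n,
\end{equation}
the second statement being for non-degenerate $x$. Attaching a sphere $A$ to the capping changes $\cA_H$ by $-\om(A)$, and changes $\mu$ and $\hmu$ by $-2c_1(A)$.

\medskip

Fix a field $\bK$. When $c_1$ vanishes on $\pi_2(M)$ we use the classical construction of Floer homology \cite{HS,PSS,MS}. For the case $a>0$ of Theorem \ref{thm:main} we take $\bK=\mathbb{Q}$, and use only the definition of $c(H)$ and properties (S1), (S2) below, which hold on all closed symplectic manifolds.

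For non-degenerate $H$, an element $z\in CF_j(H)$ is a formal $\bK$-linear combination of capped orbits of index $j$, with finitely many terms above each action level. We let $\cA_H(z)$ be the largest action of a term of $z$. The PSS isomorphism identifies $HF_j(H)$ with quantum homology in degree $n+j$. Put
\[c(H)=\inf\{\cA_H(z)\mid z\in CF_n(H)\text{ is a cycle representing }[M]\},\qquad \gamma(H)=c(H)+c(\overline H).\]
We use the following standard properties \cite{Sch,Oh,U,MS}.
\begin{enumerate}[label=(S\arabic*)]
\item The number $c(H)$ is finite, and $|c(H)-c(F)|\leq\max|H-F|$. Hence $c$ extends to all Hamiltonians, and $c(0)=0$. It depends only on the mean value of $H$ and on the class of its flow in $\til{\Ham}(M,\om)$.
\item The function $\gamma$ is symmetric and subadditive on $\til{\Ham}(M,\om)$, and $\gamma(H)>0$ whenever $\phi^1_H\neq\id$.
\end{enumerate}

Let $F$ generate a loop in $\Ham(M,\om)$. Its trajectories are contractible, and $x(t)\mapsto\phi^t_F(x(t))$ lifts to a bijection from the capped orbits of $H$ to those of $F\#H$. This bijection shifts the action by one constant, and shifts $\mu$ and $\hmu$ by another. Both constants are independent of $H$ and of the orbit \cite{Se1,MS}. If $c_1$ vanishes on $\pi_2(M)$, then by Seidel \cite{Se1} the bijection induces an isomorphism of Floer complexes, for corresponding almost complex structures. This isomorphism is linear over the Novikov field and commutes with continuation maps. We record a well-known consequence.

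\begin{lma}\label{lma:loops}
If $c_1$ vanishes on $\pi_2(M)$, then $\gamma(H)$ and the mean indices of the contractible fixed points depend only on $\phi^1_H$.
\end{lma}

\begin{proof}
The Novikov field $\Lambda$ lies in degree zero. So Floer homology is concentrated in degrees $[-n,n]$, and is one-dimensional over $\Lambda$ in degrees $\pm n$. The index shift of a loop is therefore zero.

The loop acts on $[M]$ by a non-zero element of $\Lambda$, independent of $H$. Hence $c(F\#H)-c(H)$ is independent of $H$. Comparing $H=0$ with $H=\overline F$, and using $c(F\#\overline F)=0$, we get $c(F)=-c(\overline F)$. Thus $\gamma$ vanishes on loops, and descends to $\Ham(M,\om)$ by subadditivity.
\end{proof}

Finally we recall the product, still assuming that $c_1$ vanishes on $\pi_2(M)$. Suppose that $H$ and $H^{(2)}$ are non-degenerate. Let
\[(s,t):\Sigma\to\R\times\R/\Z\]
be the holomorphic double cover with one branch point, over $(0,0)$, which is trivial over $s<0$ and connected over $s>0$. The two negative ends are the inputs. The positive end is the output. It has circumference two, and after rescaling it carries the Floer equation of $H^{(2)}$.

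The Hamiltonian-valued one-form $K_0=H_t\,dt$ on $\Sigma$ has zero curvature. Fix a family $J_0$ of compatible almost complex structures, parametrized by $\Sigma$, which agrees far out on the ends with those defining the Floer complexes. Generic perturbations $(K,J)$ of $(K_0,J_0)$, supported in a fixed compact part of $\Sigma$, are regular. Counting the rigid solutions of
\begin{equation}\label{eq:pants}
(du-X_K)^{0,1}_J=0,\qquad u:\Sigma\to M,
\end{equation}
gives a chain map $*:CF_i(H)\otimes CF_j(H)\to CF_{i+j-n}(H^{(2)})$. It induces the quantum product \cite{PSS}, for which $[M]$ is the unit. A solution with inputs $\bar x,\bar y$ and output $\bar w$ has Fredholm index $\mu(\bar x)+\mu(\bar y)-n-\mu(\bar w)$. Its energy $E(u)=\frac12\int_\Sigma|du-X_K|^2$ satisfies
\begin{equation}\label{eq:energy}
0\leq E(u)\leq\cA_H(\bar x)+\cA_H(\bar y)-\cA_{H^{(2)}}(\bar w)+\epsilon(K).
\end{equation}
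Here $\epsilon(K)$ bounds the integral of the curvature, and tends to zero as $K\to K_0$.

\section{Proofs}

\subsection{A calculation in top degree}

In this subsection and the next, $c_1$ vanishes on $\pi_2(M)$. By \eqref{eq:energy}, the product essentially does not increase action. We show that squaring in top degree does not decrease it either.

\begin{prop}\label{prop:square}
Let $H$ and $H^{(2)}$ be non-degenerate, and assume that $CF_j(H^{(2)})=0$ for all $j>n$. Let $0\neq z\in CF_n(H)$. Then there are regular data $(K,J)$ for which
\[\cA_{H^{(2)}}(z*z)\geq 2\cA_H(z).\]
\end{prop}

\begin{proof}
For an orbit $x$ of $H$, put $u_x=x\circ t:\Sigma\to M$. It satisfies $du_x=X_{K_0}$, so it is a solution of zero energy for the data $(K_0,J_0)$.

\smallskip
\emph{Step 1: every solution $u$ of zero energy for $(K_0,J_0)$ has this form.} Such a solution satisfies $du=X^t_H(u)\,dt$, and so is constant along curves on which $t$ is constant. The preimage of $(-\infty,0]\times\{0\}$ consists of two rays that meet at the branch point and run into the two inputs. Hence the input orbits have the same initial point, and are equal to one orbit $x$. The maps $u$ and $u_x$ agree at the branch point and satisfy the same ordinary differential equation along every path in $\Sigma$. Thus $u=u_x$.

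\smallskip
\emph{Step 2: the linearized operator $D$ at $u_x$ is injective.} The linearized flow defines a symplectic connection on $x^*TM$. It pulls back to a flat symplectic connection $\nabla$ on $u_x^*TM$. Since $du_x-X_{K_0}=0$, no derivative of $J_0$ enters the linearization, and $D\xi=(\nabla\xi)^{0,1}$.

Let $\xi\in\ker D$. In a local holomorphic coordinate $\sigma_1+i\sigma_2$ we have $\nabla_2\xi=J_0\nabla_1\xi$. By flatness,
\[d\big(\om(\xi,\nabla\xi)\big)=2\,\om(\nabla_1\xi,\nabla_2\xi)\,d\sigma_1\wedge d\sigma_2=2\,|\nabla_1\xi|^2\,d\sigma_1\wedge d\sigma_2.\]
As $x$ and $x^2$ are non-degenerate, $\xi$ and $\nabla\xi$ decay exponentially on the ends. Stokes' theorem gives $\nabla\xi=0$. On an end, a parallel section is independent of $s$. Since $\xi$ decays, it vanishes there, and hence everywhere.

\smallskip
\emph{Step 3: if $\mu(\bar x)=n$, then $D$ is invertible.} The index of $D$ is $n-\mu(\bar x^2)$. It is non-positive by Step 2, and non-negative by the hypothesis on $CF_*(H^{(2)})$. So $D$ is injective of index zero. In particular $\mu(\bar x^2)=n$.

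\smallskip
\emph{Step 4: the count.} Put $A=\cA_H(z)$. Finitely many terms of $z$ have action $A$, and the others have action at most $A-\delta$ for some $\delta>0$. Fix a term $\lambda\bar x$ of action $A$, with $\lambda\in\bK\setminus\{0\}$. Take regular data $(K_\nu,J_\nu)$ converging smoothly to $(K_0,J_0)$. We compute the coefficient of $\bar x^2$ in $z*z$ for large $\nu$.

Once $\epsilon(K_\nu)<\delta$, inequality \eqref{eq:energy} shows that only inputs $\bar y,\bar y'$ both of action $A$ can contribute. The corresponding solutions have energy at most $\epsilon(K_\nu)$. Consider any sequence of such solutions with $\nu\to\infty$. Their energies tend to zero, so no sphere bubbles off and no non-stationary Floer cylinder breaks off. By Gromov--Floer compactness, a subsequence converges, uniformly on the ends as well, to a solution of zero energy with the same asymptotic orbits. By Step 1 the limit is $u_x$, and $y=y'=x$. As the actions agree, also $\bar y=\bar y'=\bar x$.

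Thus, for large $\nu$, every contributing solution has inputs $\bar x,\bar x$ and lies in a prescribed neighborhood of $u_x$. By Step 3 and the implicit function theorem, there is exactly one such solution. The coefficient of $\bar x^2$ in $z*z$ is therefore $\pm\lambda^2\neq0$. Since $\bar x^2$ has action $2A$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:reverse}}

Let $H$ generate $\phi$. Choose one-periodic Hamiltonians $H_i\to H$ in $C^\infty$ such that $H_i$ and $H_i^{(2)}$ are non-degenerate. We claim that $CF_j(H_i^{(2)})=0$ for all $j>n$ when $i$ is large. Otherwise, by \eqref{eq:mean}, infinitely many $H_i^{(2)}$ have an orbit with $\hmu\geq1$. A subsequence of these orbits converges to a contractible orbit of $H^{(2)}$ with $\hmu\geq 1$, contrary to the hypothesis.

Fix a large $i$ and a cycle $z\in CF_n(H_i)$ representing $[M]$. Choose the product as in Proposition \ref{prop:square}. The cycle $z*z$ represents $[M]$. It is the only cycle that does so, because $CF_{n+1}(H_i^{(2)})=0$. Therefore
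\[c(H_i^{(2)})=\cA_{H_i^{(2)}}(z*z)\geq2\cA_{H_i}(z)\geq 2c(H_i).\]
Passing to the limit by (S1), we obtain the wrong-way inequality
\[c(H^{(2)})\geq 2c(H).\]
The hypothesis also holds for $\overline H$, and $\overline H^{(2)}=\overline{H^{(2)}}$. Adding the two inequalities gives $\gamma(\phi^2)\geq2\gamma(\phi)$.

Suppose now that all contractible periodic points have mean index zero. Applying the first part to $\phi,\phi^2,\phi^4,\ldots$ gives $\gamma(\phi^{2^j})=2^j\gamma(\phi)$ for all $j$. The sequence $\gamma(\phi^k)$ is subadditive, so by Fekete's lemma
\[\inf_k\frac{\gamma(\phi^k)}{k}=\lim_{k\to\infty}\frac{\gamma(\phi^k)}{k}=\gamma(\phi).\]
Together with the triangle inequality, this gives $\gamma(\phi^k)=k\gamma(\phi)$. \qed

\subsection{Mean index and word length}\label{subsec:index}

We now let $M$ be arbitrary, and begin with linear algebra. Write a symplectic isomorphism between Hermitian vector spaces of complex dimension $n$ as $A=A'+A''$, with $A'$ complex linear and $A''$ antilinear. Then
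\[|A'v|^2-|A''v|^2=\om(Av,AJv)=|v|^2.\]
Hence $A'$ is invertible, $\|(A')^{-1}\|\leq1$, and $\|A''(A')^{-1}\|<1$. The same argument for the transpose of $A$ gives $\|(A')^{-1}A''\|<1$. For a composition we have
\begin{equation}\label{eq:composition}
(AB)'=A'(1+Z)B',\qquad Z=(A')^{-1}A''B''(B')^{-1},\qquad\|Z\|<1.
\end{equation}
The eigenvalues of the complex linear map $1+Z$ lie in the right half-plane. So $\det_\C(1+Z)$ has an argument which is continuous in $Z$, vanishes at $Z=0$, and has absolute value at most $n\pi/2$.

For a path $A_t$ in $\Sp(2n)$ starting at the identity, let $\vartheta$ be the total change of $\frac1\pi\arg\det_\C A_t'$. By \eqref{eq:composition}, $\vartheta$ is a quasimorphism on the universal cover of $\Sp(2n)$, of defect at most $n/2$. It therefore differs from its homogenization by at most $n/2$. The homogenization is the Maslov quasimorphism \cite{BG}, which equals $-\hmu$ in our conventions. The sign reflects the fact that the flow near a maximum turns clockwise.

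Fix a compatible almost complex structure on $M$ and a unitary connection on $TM$. Let $-2\pi i\kappa$ be the curvature of $\det_\C TM$, so that $\kappa$ represents $c_1$. For a symplectic isotopy $f=\{f_t\}$ starting at the identity and a point $p\in M$, express $df_t(p)$ in a parallel unitary frame along $t\mapsto f_t(p)$. Let $\theta_f(p)$ be the value of $\vartheta$ on this path. The function $\theta_f$ is continuous on $M$, hence bounded. If $fg$ denotes the isotopy $g$ followed by the isotopy $f$, then \eqref{eq:composition} gives
\begin{equation}\label{eq:quasi}
|\theta_{fg}(p)-\theta_f(g_1(p))-\theta_g(p)|\leq n/2.
\end{equation}

Let $\bar x=(x,u)$ be a capped orbit of a Hamiltonian isotopy $f$. Relative to a unitary frame that extends over $u$, the determinant of a parallel frame along $x$ turns by the angle $2\pi\int_u\kappa$. In the former frame, the linearized flow therefore has $\vartheta=\theta_f(x(0))+2\int_u\kappa$. We conclude that
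\begin{equation}\label{eq:index}
\Big|\hmu(\bar x)+\theta_f(x(0))+2\int_u\kappa\Big|\leq n/2.
\end{equation}

Assume now that $M$ is coarsely non-positive, so that $\kappa+a\om$ lifts to $d\alpha$ with $\alpha$ bounded. Then $c_1+a[\om]$ vanishes on $\pi_2(M)$, and the quantity
\[I_H(x)=\hmu(\bar x)+2a\,\cA_H(\bar x)\]
does not depend on the capping. It is continuous in $(H,x)$ and satisfies $I_{H^{(k)}}(x^k)=kI_H(x)$. A Hamiltonian loop shifts it by a constant. So the difference of its values at two contractible fixed points depends only on $\phi^1_H$.

\begin{prop}\label{prop:word}
Let $M$ be coarsely non-positive and let $G\subset\Ham(M,\om)$ be finitely generated. There is a constant $C$ such that every $\psi\in G$ is generated by a Hamiltonian $F$ with
\[\gamma(F)\leq C\|\psi\|\qquad\text{and}\qquad|I_F(x)|\leq C\|\psi\|\quad\text{for every orbit $x$ of $F$}.\]
\end{prop}

\begin{proof}
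For each element of the finite symmetric generating set, choose a generating Hamiltonian that vanishes for $t$ near $0$. For $\psi=\id$ take $F=0$. Otherwise write $\psi$ as a word of length $w=\|\psi\|$, and let $F$ generate the concatenation $f$ of the corresponding isotopies. The bound on $\gamma(F)$ follows from (S2).

Let $(x,u)$ be a capped orbit of $F$. By \eqref{eq:index},
\[|I_F(x)|\leq\frac n2+|\theta_f(x(0))|+2a\Big|\int_0^1F(t,x(t))\,dt\Big|+2\Big|\int_u(\kappa+a\om)\Big|.\]
The second term is $O(w)$ by \eqref{eq:quasi}. The third is a sum of $w$ bounded contributions. For the last term, lift $u$ to $\til M$ and apply Stokes' theorem. It is then at most $2\sup|\alpha|$ times the length of $x$, and this length is $O(w)$. The implied constants are independent of $\psi$ and $x$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $\phi\in G\setminus\{\id\}$ be generated by $H$. By Fekete's lemma, the limit $\tau=\lim_k\|\phi^k\|/k$ exists and $\|\phi^k\|\geq\tau k$ for all $k$. We must show that $\tau>0$.

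\smallskip
\emph{The case $a=0$.} Here $c_1$ vanishes on $\pi_2(M)$ and $I_H=\hmu$. By Lemma \ref{lma:loops}, the bounds of Proposition \ref{prop:word} do not depend on the choice of a Hamiltonian. Suppose that $\tau=0$, and let $x$ be an orbit of $H^{(m)}$ for some $m\geq 1$. Then
\[k\,|\hmu(x)|=|\hmu(x^k)|\leq C\|\phi^{mk}\|=o(k),\]
so $\hmu(x)=0$. Theorem \ref{thm:reverse} now applies, and gives
\[k\,\gamma(\phi)=\gamma(\phi^k)\leq C\|\phi^k\|=o(k).\]
Thus $\gamma(\phi)=0$, which contradicts (S2).

\smallskip
\emph{The case $a>0$.} Choose non-degenerate Hamiltonians $H_i\to H$ in $C^\infty$. By the definition of $c(H_i)$, there is a capped orbit $\bar x_i$ of $H_i$ of index $n$ and action at least $c(H_i)$. Applying this to $\overline{H_i}$ and reversing the orbit, we find a capped orbit $\bar y_i$ of $H_i$ of index $-n$ and action at most $-c(\overline{H_i})$. By \eqref{eq:mean} we have $\hmu(\bar x_i)\geq0\geq\hmu(\bar y_i)$. Hence
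\[I_{H_i}(x_i)-I_{H_i}(y_i)\geq2a\,\gamma(H_i).\]
Passing to convergent subsequences, we get orbits $x,y$ of $H$ with $I_H(x)-I_H(y)\geq 2a\gamma(H)$. Differences of $I$ do not depend on the choice of a Hamiltonian. So Proposition \ref{prop:word} gives
\[2ak\,\gamma(H)\leq I_{H^{(k)}}(x^k)-I_{H^{(k)}}(y^k)\leq2C\|\phi^k\|.\]
By (S2), it follows that $\tau\geq a\gamma(H)/C>0$. \qed

\subsection{Proof of Theorem \ref{thm:torus}}

Write $M=\R^{2n}/\Z^{2n}$, and take $\bK=\mathbb{F}_2$. For $\psi\in\Ham(M)$, let $\til\psi$ be the lift to $\R^{2n}$ obtained by lifting a Hamiltonian isotopy. Its fixed points are the lifts of the contractible fixed points of $\psi$.

\begin{lma}\label{lma:viterbo}
There is a constant $C_0$ such that $\gamma(\psi)\leq C_0\max_p|\til\psi(p)-p|$ for all $\psi\in\Ham(M)$.
\end{lma}

\begin{proof}
For the torus, the main theorem of \cite{S} states that the spectral distance between any two closed exact Lagrangians in the unit codisk bundle is bounded by a constant. Fiberwise scaling multiplies all actions by the scaling factor. So in the codisk bundle of radius $R$ the bound is linear in $R$.

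Identify $T^*M$ with $M\times\R^{2n}$ by $v\mapsto\om(v,\cdot)$. The map $(q,v)\mapsto(q-v/2,q+v/2)$ is a symplectic covering of $(M\times M,-\om\oplus\om)$, and takes the zero section diffeomorphically to the diagonal. If $H$ generates $\psi$, then the lift of $\id\times\phi^t_H$ moves the zero section to the exact Lagrangian
\[L_\psi=\Big\{\Big(\tfrac12\big(p+\til\psi(p)\big),\ \til\psi(p)-p\Big)\Big\}.\]
The chords of the diagonal in the class of the constant path, and the Floer strips between them, lift uniquely to chords and strips with boundary on the zero section. So the filtered Floer complex of $L_\psi$ and the zero section is the filtered Floer complex of the diagonal in this class. The latter computes the spectral invariants of $H$ \cite{LZ}. Hence the spectral distance from $L_\psi$ to the zero section equals $\gamma(\psi)$, and the lemma follows.
\end{proof}

In Section \ref{subsec:index} use a constant complex structure and the trivial connection, so that $\kappa=0$. For $\psi\in\Symp_0(M)$, choose a symplectic isotopy $f$ from $\id$ to $\psi$ and a lift $\til\psi$, and put
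\[\ell(\psi)=\diam\{\til\psi(p)-p\mid p\in\R^{2n}\}+\osc\theta_f+n,\]
where $\osc=\max-\min$. The function $\pi\theta_f$ is a continuous argument of $\det_\C(d\psi)'$, so it is determined by $\psi$ up to a constant. Thus $\ell(\psi)$ is independent of the choices. By \eqref{eq:quasi}, $\ell$ is subadditive. In particular, on every finitely generated subgroup it is bounded by an affine function of the word length.

We also have
\begin{equation}\label{eq:second}
\ell(\psi)\leq n+C_1\max|d^2\psi|.
\end{equation}
Indeed, $d\til\psi-\id$ has mean value zero. So it is bounded by a multiple of $\max|d^2\psi|$, and hence so is the diameter term. Moreover,
\[\pi\,d\theta_f=\operatorname{Im}\operatorname{tr}_\C\big((A')^{-1}dA'\big),\qquad A=d\psi,\]
and $\|(A')^{-1}\|\leq1$. This bounds $\osc\theta_f$ in the same way.

We claim that $\sigma=\lim_k\ell(\phi^k)/k$ is positive. Note first that every Hamiltonian diffeomorphism of $M$ has a contractible fixed point with $|\hmu|\leq 2n$. To see this, take a limit of orbits of index $n$ of non-degenerate perturbations.

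Suppose that some $\phi^m$ has a contractible fixed point $x$ with $\hmu(x)\neq0$. Compare $x^k$ with a contractible fixed point of $\phi^{mk}$ for which $|\hmu|\leq2n$. By \eqref{eq:index}, we get $\ell(\phi^{mk})\geq k|\hmu(x)|-2n$, so $\sigma>0$.

Otherwise $\gamma(\phi^k)=k\gamma(\phi)$, by Theorem \ref{thm:reverse}. The displacement of $\til\phi^k$ vanishes at some point, so Lemma \ref{lma:viterbo} gives $\ell(\phi^k)\geq k\gamma(\phi)/C_0$. Again $\sigma>0$.

By subadditivity, $\ell(\phi^k)\geq\sigma k$ for all $k$. This proves that $\phi$ is undistorted. By \eqref{eq:second}, it also proves the bound on second derivatives for large $k$. Finally, $d^2\phi^k$ cannot vanish identically for any $k\geq1$. Otherwise $\phi^k$ would be a translation, and $\ell$ would be constant on its iterates. Decreasing $\tau$ therefore gives the bound for all $k$. \qed

\subsection{Proofs of Corollaries \ref{cor:groups} and \ref{cor:abelian}}

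\begin{proof}[Proof of Corollary \ref{cor:groups}]
A non-abelian nilpotent group contains elements $g,h$ whose commutator $z=[g,h]$ is central and non-trivial. Then $z^{k^2}=[g^k,h^k]$ has length at most $4k$ in $\langle g,h\rangle$, which contradicts Theorem \ref{thm:main}. This proves (i).

A lattice as in (ii) meets the unipotent radical of a cusp stabilizer in a lattice of that radical \cite{GR}. The radical is a non-abelian nilpotent Lie group, so its lattices are non-abelian and nilpotent. Hence (ii) follows from (i).

For (iii) we follow \cite{P}. By Lubotzky, Mozes and Raghunathan \cite{LMR}, $\Gamma$ contains an element $u$ of infinite order with $\|u^k\|=O(\log k)$. By Theorem \ref{thm:main}, $u$ lies in the kernel. The kernel is thus infinite, and has finite index by the normal subgroup theorem of Margulis. So the image is finite. It is trivial, because a non-trivial element of finite order is distorted.
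\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:abelian}]
Suppose that all contractible fixed points of all elements of a subgroup $G$ have mean index zero. By Theorem \ref{thm:reverse}, $\gamma$ is then a symmetric subadditive function on $G$ with $\gamma(g^k)=|k|\gamma(g)$ for all $k\in\Z$. The main theorem of \cite{Poly} states that such a function vanishes on commutators. By (S2), $G$ is abelian.
\end{proof}

\end{document}
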